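# Mukai flops and deformations of arbitrary symplectic resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two symplectic resolutions of any symplectic variety, projective or not, are connected by Mukai flops in codimension 2. The corresponding statement in codimension 3 is false. We also prove that any two symplectic resolutions of an affine symplectic variety are deformation equivalent, assuming neither projectivity nor a $\mathbb C^*$-action. Both results rest on a third: a symplectic variety that has a symplectic resolution has a projective one.

## 1. Introduction

A *variety* is an integral separated scheme of finite type over $\mathbb C$. Let $(Y,\omega)$ be a symplectic variety of dimension $2n$ in the sense of [Be]. A *symplectic resolution* is a proper birational morphism $X\to Y$ from a smooth variety on which $\omega$ extends to a symplectic form. **It is not assumed to be projective.** Resolutions are taken up to isomorphism over $Y$. Algebraic spaces that are not schemes are not considered.

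Let $P\subset X$ be smooth and closed, with each component a $\mathbb P^l$-bundle of codimension $l\ge2$. The *Mukai flop* along $P$ blows up $P$ and contracts the other ruling of the exceptional divisor. We call it *elementary* if $P$ is connected and $l=2$. As in [HY], the base of the bundle need not embed in $Y$. In our constructions it is a finite étale cover of a symplectic leaf of $Y$.

### Previous results

Fu [Fu2] proved that two projective symplectic resolutions of $\mathbb C^{2n}/G$ are connected by Mukai flops in codimension 2, and that they are deformation equivalent if $n=2$. He stated the two corresponding conjectures for general symplectic varieties, going back to Hu–Yau [HY] and Fu–Namikawa [FN]. The best other results I know are the following.

* **Flops.** The Hu–Yau conjecture holds for projective resolutions in dimension 4 [WW, Ma] and for nilpotent orbit closures [Fu1]. Amerik, Soldatenkov and Verbitsky proved its version for compact hyperkähler manifolds [ASV].
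* **Deformations.** Building on Kaledin [Ka2], Namikawa proved deformation equivalence of *projective* resolutions when $Y$ is affine with a *good $\mathbb C^*$-action* for which $\omega$ has positive weight [Na, Cor. 25]. Without the action, his deformations are not algebraized. Xu and Zhuang [XZ] provide such an action on formal germs, but not on a general affine $Y$.
* **Smoothness.** If $Y$ has a *projective* symplectic resolution, then all its projective $\mathbb Q$-factorial terminalizations are smooth [Na, Cor. 31].
* **Nonprojective resolutions.** These exist already in dimension 4 [AP, KS]. Hubbard classified them for hyperpolygon cones [Hub]. Kaplan and Schedler [KS, §1.1] raise the questions whether proper resolutions are finite in number and whether they are in some sense equivalent.

### New results

Let $Y^{(k)}\subset Y$ be the union of the symplectic leaves of codimension at most $k$. It is open. In the three theorems, $Y$ is a symplectic variety that has a symplectic resolution.

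**Theorem A.** *Let $X,X'$ be symplectic resolutions of $Y$.*

1. *Their restrictions over $Y^{(4)}$ have complements of codimension at least 3. These restrictions are connected by a finite sequence of elementary Mukai flops between symplectic resolutions of $Y^{(4)}$.*
2. *If $X,X'$ are projective over $Y$, they are joined by a chain of projective symplectic resolutions of $Y$ in which consecutive terms, over $Y^{(4)}$, agree or differ by a Mukai flop with centre of codimension 2.*
3. *The graph whose vertices are the symplectic resolutions of $Y^{(4)}$, and whose edges are the elementary Mukai flops, is a finite median graph.*

A connected graph is *median* if for any three vertices there is a unique vertex lying on a shortest path between each two of them. Theorem 5.4 describes the graph explicitly. In dimension 4 it classifies all symplectic resolutions of $Y$ and determines which are projective.

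**Theorem B.** *Every projective $\mathbb Q$-factorial terminalization of $Y$ is smooth. In particular, $Y$ has a projective symplectic resolution. Every symplectic resolution is a union of open subsets of projective ones, and there are only finitely many symplectic resolutions.*

**Theorem C.** *Suppose $Y$ is affine. There are an affine variety $\mathcal Y$ and a flat morphism $t:\mathcal Y\to\mathbb A^1$ with $t^{-1}(0)=Y$ that have the following property. Every symplectic resolution $X\to Y$ is the fibre over $0$ of a proper morphism of varieties $\mathcal X\to\mathcal Y$ that is an isomorphism over $t\neq0$, with $\mathcal X$ smooth over $\mathbb A^1$. In particular, any two symplectic resolutions of $Y$ are deformation equivalent.*

**Proposition D.** *There is an affine symplectic eightfold with exactly two symplectic resolutions, both projective, such that the map between them does not become a Mukai flop after removing closed subsets of codimension greater than 3.*

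Thus Conjecture 1 of [Fu2] holds in full, remains true without projectivity, and is sharp. Conjecture 2 of [Fu2] holds for all affine $Y$; I make no claim about it for other $Y$.

Theorem A(2) follows fairly quickly from [BCHM], [Na] and [WW], by wall crossing as in [ASV] and reduction to dimension 4 as in [Fu2]. The main work lies in removing projectivity and the $\mathbb C^*$-action.

## 2. Preliminaries

A *model* is a normal variety proper and birational over $Y$. We identify each scheme-theoretic point of a model with its local ring in $K=\mathbb C(Y)$. Thus $X\cap X'$ is the largest open set on which two models agree. A *terminalization* is a projective crepant $\mathbb Q$-factorial terminal model.

**Symplectic singularities.** We use the following facts from [Be] and [Ka1, Thm. 2.3, Lemmas 2.9, 2.11].

* $Y$ has rational Gorenstein singularities. A resolution is symplectic if and only if it is crepant.
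* $Y$ has finitely many symplectic leaves. They are smooth, connected and locally closed. The rank of the Poisson tensor at a closed point is the dimension of its leaf.
* On a projective resolution, the restriction of $\omega$ to a subvariety is generically pulled back from the image of that subvariety in $Y$.
* Projective symplectic resolutions are semismall.

If $f:T\to Y$ is a projective crepant model, then $T$ is symplectic and $f$ is Poisson. We record three consequences.

**(S1)** The map $f$ is an isomorphism over $Y_{\rm reg}$. Also $f^{-1}(Y^{(k)})\subset T^{(k)}$, since the Poisson rank at $x$ is at least that at $f(x)$.

**(S2)** Every prime divisor of $T$ meets $f^{-1}(Y^{(2)})$. Indeed, $\omega$ has generic rank $2n-2$ on it, so its image has dimension at least $2n-2$.

**(S3)** If $T$ is terminal, it has no leaves of codimension 2. So it is smooth over $Y^{(2)}$, and over $Y^{(4)}$ its singular locus is a disjoint union of closed leaves of codimension 4. Each of these is finite étale over a leaf of $Y$, the map being a proper Poisson map of symplectic manifolds of equal dimension.

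**Minimal models.** We use the following consequences of [BCHM, Cors. 1.3.2, 1.4.2, 1.4.3] and [HK]. They are usually stated for quasi-projective $Y$. They hold for any $Y$ because finite generation is local on the base; see [LM] for the minimal model program in this generality.

**(M1)** The minimal model program with scaling over $Y$ terminates for any projective resolution of $Y$.

**(M2)** There are finitely many terminalizations $X_1,\dots,X_r$, with $r\ge1$. They agree in codimension 1 and have a common space $N=N^1(X_i/Y)_{\mathbb R}$. Their nef cones are the maximal cones of a rational polyhedral fan, whose support is the convex movable cone. Let $M$ be the interior of the movable cone.

**(M3)** Each $\theta\in M$ has an ample model $T_\theta$, which depends only on the cone containing $\theta$ in its relative interior. If $\theta$ is nef on $X_i$, there is a small contraction $X_i\to T_\theta$. Hence $T_\theta$ is crepant and terminal. For $\theta'$ near $\theta$ there is a small projective morphism $T_{\theta'}\to T_\theta$.

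Any two $X_i$ are joined by a chain in which consecutive terms map to a common $T_\theta$ with $\theta\in M$. By (S1)–(S3), all $X_i$ therefore have the same restriction $U$ over $Y^{(2)}$. The variety $U$ is smooth, and $X_i\setminus U$ has codimension at least 2.

**Lemma 2.1.** *Every affine open subset $V$ of a symplectic resolution $X$ is an open subset of some $X_i$.*

*Proof.* Take the closure of $V$ in some $\mathbb P^m\times Y$ and resolve it away from $V$. This gives a projective resolution $W\to Y$ containing $V$. Its relative canonical divisor $E$ is effective, exceptional and disjoint from $V$.

Run the program (M1) on $W$. Each contracted curve has negative degree on the transform of $E$, so it lies in the support of that transform. Hence $V$ is untouched at every step. At the end, the transform of $E$ is nef and exceptional, so it is zero by the negativity lemma. The final model is therefore a terminalization. ∎

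## 3. Proof of Theorem B

Assume that $Y$ is affine, except in the last paragraph of this section. The construction in §3.1 and the case $i=1$ of Lemma 3.1 are due to Kaledin [Ka2, Ka3] and, in the singular setting, Namikawa [Na]. So is the idea of detecting smoothness through local triviality. We include proofs in the form we need.

### 3.1. Twistor deformations

For a Poisson variety $V$, consider $\mathcal P=\mathcal O_V[[t]][u^{\pm1}]$, graded by degree in $u$. Extend the bracket by letting $t,u$ commute with $\mathcal O_V$ and setting $\{t,u\}=u$. Let $\mathcal G$ be the sheaf of graded Poisson automorphisms of $\mathcal P$ that fix $t$ and induce the identity on $\mathcal P_0/t=\mathcal O_V$.

For each unit $g$ of $\mathcal O_V[[t]]$ there is a unique $\gamma_g\in\mathcal G$ with $\gamma_g(u)=gu$. Indeed,
$$\partial_g=(gu)^{-1}\{\,\cdot\,,gu\}=\partial_t+g^{-1}\{\,\cdot\,,g\}$$
is a Poisson derivation of $\mathcal P_0$ with $\partial_gt=1$. The automorphism must send $a\in\mathcal O_V$ to its unique lift killed by $\partial_g$, namely $\sum_k(-t)^k\partial_g^k(a)/k!$, and this prescription defines it.

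If $g\equiv1\bmod t^k$, then $\gamma_g$ is the identity on $\mathcal P_0/t^{k+1}$. It follows that the subgroups $\mathcal G_k=\{\gamma_g:g\equiv1\bmod t^k\}$ satisfy $\mathcal G/\mathcal G_1=\mathcal O_V^\times$, and that $\mathcal G_k/\mathcal G_{k+1}\cong\mathcal O_V$ is central in $\mathcal G/\mathcal G_{k+1}$ for $k\ge1$.

Consequently the cocycle of a line bundle $L$ lifts to a $\mathcal G$-cocycle $(\gamma_{g_{ab}})$ if $H^2(V,\mathcal O)=0$. The lift is unique up to equivalence if $H^1(V,\mathcal O)=0$. Gluing the sheaves $\mathcal P_0$ gives a formal deformation $\mathfrak V$ of $V$ that is Zariski locally trivial, the *twistor deformation*. Gluing the sheaves $\mathcal P_1$ gives a lift of $L$ with transition functions $g_{ab}$.

Choose an ample $L$ on $X_1$ such that $L|_U$ extends to a line bundle on every $X_i$. Since $Y$ has rational singularities, $H^q(X_i,\mathcal O)=0$ for $q>0$. We obtain twistor deformations $\mathfrak X_i$. Moreover
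$$H^1(U,\mathcal O)=H^1(Y^{(2)},\mathcal O)=0,$$
because $Y$ is Cohen–Macaulay and $Y\setminus Y^{(2)}$ has codimension at least 4. We may therefore identify all the $\mathfrak X_i|_U$ with a single $\mathfrak U$.

For $V$ open in some $X_i$, put
$$\mathcal A(V)=\Gamma(V\cap U,\mathcal O_{\mathfrak U}),\qquad A=\mathcal A(U).$$
By local triviality and normality, $\mathcal A(V)=\Gamma(V,\mathcal O_{\mathfrak X_i})$ for *every* $i$ with $V\subset X_i$.

The ring $A$ is $t$-adically complete and $t$-torsion-free. Since $H^1(U,\mathcal O)=0$, we have $A/t=\mathcal O(Y)$. So $A$ is a quotient of some $\mathbb C[x_1,\dots,x_m][[t]]$. It is excellent [Va], and $A[1/t]$ is an affinoid algebra over $\mathbb C((t))$.

Line bundles lift from $X_i$ to $\mathfrak X_i$. By Grothendieck's existence theorem, $\mathfrak X_i$ is the completion of a projective $A$-scheme $\mathcal X_i$, and $\Gamma(\mathcal X_i,\mathcal O)=A$.

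**Lemma 3.1.** *Each $\mathcal X_i\to\operatorname{Spec}A$ is an isomorphism over $\operatorname{Spec}A[1/t]$.*

*Proof.* First let $i=1$. It suffices to exclude positive-dimensional fibres over closed points of $\operatorname{Spec}A[1/t]$.

Let $\widetilde X\to X_1$ be the functorial resolution. Local vector fields lift to it [GKK, Cor. 4.7]. The gluing maps of $\mathfrak X_1$ are exponentials of series of vector fields, so they lift as well. We get a deformation $\widetilde{\mathfrak X}\to\mathfrak X_1$. Since $H^2(\widetilde X,\mathcal O)=0$, it algebraizes to a projective morphism $\widetilde{\mathcal X}\to\mathcal X_1$. This morphism is surjective, because it pushes $\mathcal O$ forward to $\mathcal O$.

In the $a$-th product chart of $\widetilde{\mathfrak X}$, the form $\omega$ defines a continuous 2-form $\omega_a$ over $\mathbb C$. Over the smooth locus, $\mathcal G$ preserves the symplectic form $\omega\pm dt\wedge du/u$ of $\mathcal P$. Hence
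$$\omega_a-\omega_b=\pm\,dt\wedge dg_{ab}/g_{ab}\tag{1}$$
on a dense open set of each overlap, and so on the whole overlap.

Suppose there is a positive-dimensional fibre. Then for some $\tau=t^{1/e}$ there is a smooth projective curve $C$ over $\mathbb C((\tau))$ mapping to $\widetilde{\mathcal X}$, whose image in $\mathcal X_1$ is a curve in that fibre. The lift of $L$ has positive degree on $C$. Extend the map to a regular projective model of $C$ over $\mathbb C[[\tau]]$, with completion $\mathfrak C$. The map of sheaves of continuous differentials
$$dt\wedge{}:\ \Omega^1_{\mathfrak C/\mathbb C[[\tau]]}\longrightarrow\Omega^2_{\mathfrak C/\mathbb C}$$
has kernel and cokernel killed by a power of $t$, since $C$ is smooth. By (1), the class of $(dg_{ab}/g_{ab})$ in $H^1(\Omega^1_{\mathfrak C/\mathbb C[[\tau]]})$ is killed by a power of $t$. By the theorem on formal functions, the lift of $L$ has zero Chern class in $H^1(C,\Omega^1_C)$. This is a contradiction.

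Now let $i$ be arbitrary. Choose an ample bundle on $X_i$ whose restriction to $U$ extends to a line bundle on $X_1$. Lift these two bundles to $\mathcal L_i$ on $\mathcal X_i$ and $\mathcal L_i'$ on $\mathcal X_1$. They are isomorphic on $\mathfrak U$, since $H^1(U,\mathcal O)=0$. Sections can be computed on $\mathfrak U$, so
$$R_i:=\bigoplus_{m\ge0}\Gamma(\mathcal X_i,\mathcal L_i^{m})\cong\bigoplus_{m\ge0}\Gamma(\mathcal X_1,(\mathcal L_i')^{m}).$$
By the first case, $R_i[1/t]=\operatorname{Sym}Q_i$ for an invertible $A[1/t]$-module $Q_i$. As $\mathcal X_i=\operatorname{Proj}R_i$, the lemma follows. ∎

**Lemma 3.2.** *For $V$ affine open in some $X_i$, the homomorphism $A[1/t]\to\mathcal A(V)[1/t]$ is regular, and in particular flat.*

*Proof.* By faithfully flat descent the assertion is local on $V$. So assume $V=\mathcal V\cap X_i$ with $\mathcal V\subset\mathcal X_i$ affine open. Then $\mathcal A(V)$ is the $t$-adic completion of the excellent ring $\mathcal O(\mathcal V)$, and the completion map is regular. Now apply Lemma 3.1. ∎

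### 3.2. Nonprojective resolutions

Let $X$ be any symplectic resolution of $Y$, with a finite affine cover $(V_a)$. By Lemma 2.1 we can form the alternating Čech complex
$$0\to A\to\prod_a\mathcal A(V_a)\to\prod_{a<b}\mathcal A(V_a\cap V_b)\to\cdots\to0.\tag{2}$$

**Lemma 3.3.** *The complex (2) is exact after tensoring over $A$ with any $A[1/t]$-module.*

*Proof.* Modulo $t$ it is exact, because $Y$ is affine with rational singularities. Its terms are complete and $t$-torsion-free, so it is exact. After inverting $t$ it is a bounded exact complex of flat modules, by Lemma 3.2. Such a complex stays exact under any tensor product. ∎

*Proof of Theorem B.* By Lemmas 3.2 and 3.3, the map $A[1/t]\to\prod_a\mathcal A(V_a)[1/t]$ is faithfully flat. Each $\mathcal A(V_a)$ is regular, since it is complete and $t$-torsion-free with regular reduction $\mathcal O(V_a)$. Hence **$A[1/t]$ is regular**.

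Let $V\subset X_i$ be an affine open set on which $\mathfrak X_i$ is trivial. By Lemma 3.2, the ring $\mathcal A(V)[1/t]\cong\mathcal O(V)((t))$ is regular. It is faithfully flat over $\mathcal O(V)$, so $V$ is smooth. Thus every $X_i$ is smooth.

Now let $Y$ be arbitrary. Smoothness of the $X_i$ is local on $Y$, and Lemma 2.1 gives the covering statement. For finiteness, take a model $W$ with morphisms $p_i:W\to X_i$. For a resolution $X$ and a point $w\in W$, the set $\{p_1(w),\dots,p_r(w)\}$ has exactly one element in $X$, namely the centre on $X$ of any valuation dominating $w$. Partition $W$ into finitely many connected locally closed pieces on which the relations $p_i(w)=p_j(w)$ are constant. On each piece the conditions $p_i(w)\in X$ define open sets that cover the piece and are pairwise equal or disjoint. So each condition holds everywhere or nowhere on the piece. This leaves finitely many possibilities for $X=\bigcup_i(X\cap X_i)$. ∎

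## 4. Proof of Theorem C

Keep the notation of §3, with $Y$ affine. We use three algebraization results.

* **[El, Thm. 7].** A $t$-adically complete $\mathbb C[[t]]$-algebra, topologically of finite type and with smooth generic fibre, is the completion of a finitely generated $\mathbb C[t]$-algebra.
* **[El, Thm. 3].** Let $(S,t)$ be a Noetherian henselian pair. A finite $\widehat S$-module that is locally free where $t\ne0$ is the completion of a finite $S$-module.
* **Formal gluing [St, Tag 05ES].** Giving an $S$-module is equivalent to giving an $\widehat S$-module, an $S[1/t]$-module, and an isomorphism between them over $\widehat S[1/t]$. The equivalence respects tensor products.

**Step 1: the projective resolutions.** The affinoid algebra $A[1/t]$ is regular in characteristic zero, hence smooth. So $A=\widehat{A_0}$ for a finitely generated $\mathbb C[t]$-algebra $A_0$. Let $S$ be the henselization of $A_0$ along $t$.

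The invertible modules $Q_i$ descend to $S[1/t]$. By formal gluing, $R_i$ descends to a graded $S$-algebra, which is finitely generated by faithful flatness. Take its Proj and replace $A_0$ by a suitable étale neighbourhood of $t=0$. We obtain projective morphisms
$$\mathcal Z_i\to\mathcal Y=\operatorname{Spec}A_0,\qquad \mathcal Z_i\otimes_{A_0}A=\mathcal X_i,$$
that are isomorphisms over $\mathcal Y^*=\{t\ne0\}$.

These schemes are $t$-torsion-free with normal special fibres, so they are normal along $t=0$. Since $A[1/t]$ is regular, the closure of the singular locus of $\mathcal Y^*$ misses $Y$. After shrinking $\mathcal Y$ around $Y$ and using generic smoothness, $\mathcal Y$ is a normal affine variety, the $\mathcal Z_i$ are normal varieties, and $\mathcal Y^*$ is smooth over $\mathbb A^1$. This proves the theorem for projective resolutions.

**Step 2: limits of arcs.** Let $X$ be any symplectic resolution. An *arc* is a map $\alpha:\operatorname{Spec}\mathbb C[[\tau]]\to\mathcal Y$ with closed point in $Y$ and generic point in $\mathcal Y^*$. It makes $\mathbb C[[\tau]]$ a finite $A$-algebra. It lifts uniquely to each $\mathcal Z_i$, with limit point $\alpha_i\in X_i$. We claim:

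(a) if $\alpha_i\in X_i\cap X_j$, then $\alpha_j=\alpha_i$;

(b) the set $\Sigma=\{\alpha_1,\dots,\alpha_r\}\cap X$ has exactly one element.

Put $k=\mathbb C((\tau))$. The scheme $\mathcal X_i\otimes_A\mathbb C[[\tau]]$ has generic fibre $\operatorname{Spec}k$. So, modulo $\tau$-power torsion, it is the lifted arc. For affine open $V\subset X_i$ it follows that
$$\mathcal A(V)\otimes_Ak=\begin{cases}k&\text{if }\alpha_i\in V,\\0&\text{otherwise.}\end{cases}$$
The left side does not depend on $i$, which gives (a). It follows that $\mathcal A(V)\otimes_Ak=k^{\Sigma\cap V}$ for every affine open $V\subset X$. Tensoring (2) with $k$ and using Lemma 3.3 gives $k\cong k^\Sigma$, which is (b).

**Step 3: gluing.** Let $\mathcal Z_i^\circ=\mathcal Y^*\cup(X\cap X_i)$, an open subset of $\mathcal Z_i$. Let $G_{ij}$ be the closure of $\mathcal Y^*$ in $\mathcal Z_i^\circ\times_{\mathcal Y}\mathcal Z_j^\circ$. Every closed point of $G_{ij}$ or $\mathcal Z_i$ over $t=0$ is the limit of an arc. By (a) and (b), the special fibre of $G_{ij}$ is therefore, as a set, the diagonal of $X\cap X_i\cap X_j$.

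By Zariski's main theorem, both projections from $G_{ij}$ are open immersions. The $\mathcal Z_i^\circ$ thus glue to a scheme $\mathcal X$, which is separated because the $G_{ij}$ are closed. Its special fibre is $X$, and the rest of it is $\mathcal Y^*$. It is flat over $\mathbb A^1$ with smooth fibres.

Finally, let $\mathcal W$ be the closure of $\mathcal Y^*$ in $\mathcal Z_1\times_{\mathcal Y}\dots\times_{\mathcal Y}\mathcal Z_r$. By (b), the preimages of the $\mathcal Z_i^\circ$ cover $\mathcal W$. We get a surjective morphism $\mathcal W\to\mathcal X$, so $\mathcal X$ is proper over $\mathcal Y$. ∎

## 5. Proof of Theorem A

### 5.1. The local model

Wierzba and Wiśniewski proved the following [WW, Thm. 1.1]. A small projective contraction of a smooth symplectic fourfold onto a normal quasi-projective variety is, near each nontrivial fibre, analytically isomorphic to the contraction $T^*\mathbb P^2\to\overline{\mathcal O}$ of the zero section.

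**Lemma 5.1.** *Let $V$ be a symplectic variety whose singular locus is a single leaf $B$ of codimension 4. Every projective symplectic resolution $f:V'\to V$ is, analytically locally along $B$, the product of $T^*\mathbb P^2\to\overline{\mathcal O}$ with a polydisc. Two distinct such resolutions differ by the elementary Mukai flop along the preimage of $B$.*

*Proof.* Near $b\in B$ choose regular functions $h_1,\dots,h_{2n-4}$ that restrict to local coordinates on $B$ centred at $b$. The matrix $(\{h_i,h_j\})$ is invertible near $b$. So there are $\mathcal O_V$-linear combinations $\xi_i$ of their Hamiltonian fields with $\xi_i(h_j)=\delta_{ij}$, defined compatibly on $V$ and $V'$.

Since $f$ is proper, the flows of these fields identify $f$, near $b$, with the product of a polydisc and the restriction $f_b:V'_b\to V_b$ over $\{h=0\}$. In particular $V_b$ is normal near $b$. Invertibility of the matrix also shows that the algebraic fourfold $V'_b$ is smooth and symplectic. Semismallness gives $\dim f^{-1}(b)\le2$, so [WW] applies to $f_b$.

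It follows that $P=f^{-1}(B)$ is a $\mathbb P^2$-bundle over $B$ and that $\operatorname{Bl}_PV'=\operatorname{Bl}_BV$. The exceptional divisor is a bundle over the connected variety $B$, whose fibre is the flag variety in $\mathbb P^2\times\mathbb P^{2*}$. Distinct resolutions contract its two distinct rulings. ∎

*Proof of Theorem A(2).* Join ample classes of $X$ and $X'$ by a general segment in $M$. The terminalizations along it are smooth by Theorem B. Consecutive ones map to a common $T_\theta$. Apply (S3) and Lemma 5.1 to $T_\theta$ over $Y^{(4)}$. ∎

The codimension bound in A(1) follows from Theorem B and semismallness. For the rest of Theorem A we replace $Y$ by $Y^{(4)}$. **From now on in this section, $Y=Y^{(4)}$.**

### 5.2. Walls

Let $\theta\in M$, let $B$ be a component of $\operatorname{Sing}T_\theta$, and put $V=(T_\theta)_{\rm reg}\cup B$. Restricting some $X_i\to T_\theta$ gives a resolution $V^+\to V$ as in Lemma 5.1. Let $\ell_B\in N^*\setminus\{0\}$ be the degree on a line in a fibre. By the base point free theorem, a rational class lies in $\ker\ell_B$ exactly when it is $\mathbb Q$-Cartier along $B$. So $\ker\ell_B$ depends only on the local rings in $B$.

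For rational $\theta'$ near $\theta$, choose an integral divisor $D$ representing a positive multiple of $\theta'$. Over $V$, the model $T_{\theta'}$ is $\operatorname{Proj}\bigoplus_m\mathcal O_V(mD)$ [KM, Lemma 6.2]. This is unchanged if $D$ is rescaled positively or altered by a $\mathbb Q$-Cartier divisor. It therefore depends only on the sign of $\ell_B(\theta')$. Since the fan is rational, the same holds for real $\theta'$.

The sign $0$ gives $V$, and the sign $+$ gives $V^+$. The sign $-$ gives a model $V^-\ne V^+$. It is smooth, because for general $\theta'$ it is open in some $X_j$. Let $P_B^\pm\subset V^\pm$ be the preimages of $B$. By Lemma 5.1 they are exchanged by an elementary Mukai flop. To summarize:

**(W)** *For $\theta'$ near $\theta$, the model $T_{\theta'}$ is obtained from $T_\theta$ by replacing each singular component $B$ with $\pm\ell_B(\theta')>0$ by $P_B^\pm$, and changing nothing else.*

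Let $\mathcal B$ be the finite set of all singular components of all $T_\theta$ with $\theta\in M$, regarded as sets of local rings. Fix $\ell_B$ for each $B\in\mathcal B$, and put $H_B=M\cap\ker\ell_B$.

**Lemma 5.2.** *$B$ is a singular component of $T_\theta$ if and only if $\theta\in H_B$. The sets $P_B^\pm$ do not depend on $\theta\in H_B$.*

*Proof.* If $B\subset T_\theta$, then $\theta$ is $\mathbb R$-Cartier along $B$, so $\theta\in H_B$. By (W), the set of such $\theta$ is open in $H_B$. It is also closed, since (W) shows that every singular component of a nearby $T_{\theta'}$ is one of $T_\theta$. As $H_B$ is convex, this set is all of $H_B$. By (W) again, $P_B^\pm$ are locally constant along $H_B$. ∎

A *valuation* will mean a valuation ring of $K$ that has a centre on $Y$. For a valuation $v$, let $\mathcal B_v$ be the set of $B\in\mathcal B$ on which $v$ has a centre. Then $B\in\mathcal B_v$ if and only if $v$ has a centre on $P_B^+$, and the same holds for $P_B^-$.

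The walls $H_B$ with $B\in\mathcal B_v$ are **pairwise disjoint**. Otherwise $v$ would have centres on two disjoint singular components of a single $T_\theta$. Call the components of $M\setminus\bigcup_{B\in\mathcal B_v}H_B$ the *$v$-rooms*.

For a point $x$ of some $X_i$, put $M_x=\{\theta\in M:x\in T_\theta\}$. This is a version of the orbit cones of Cox ring theory, which are used in [Hub].

**Lemma 5.3.** *If $v$ dominates $x$, then $M_x$ is a single $v$-room.*

*Proof.* For $\theta$ on a wall of $\mathcal B_v$, the centre of $v$ on $T_\theta$ is singular, so it is not $x$. Off these walls the centre is a smooth point, and by (W) it is locally constant in $\theta$. Thus $M_x$ is a nonempty union of rooms.

Suppose it contains two rooms, separated by $H_B$ with $B\in\mathcal B_v$. Choose general rational classes $\theta_1,\theta_2$ in them, scaled so that $\theta=\theta_1+\theta_2\in H_B$. Restrict to an affine neighbourhood of the image of $x$ in $Y$. Represent $\theta_j$ by an effective ample $\mathbb Q$-divisor $D_j$ on the smooth variety $T_{\theta_j}$ that misses $x$. Use the same letters for strict transforms.

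The variety $T_{\theta_1}\setminus(D_1\cup D_2)$ contains $x$. It is affine, being the complement of a divisor in a smooth affine variety. The variety $T_\theta\setminus(D_1\cup D_2)$ is affine because $D_1+D_2$ is ample on $T_\theta$. These two normal affine varieties agree in codimension 1, so they coincide. Hence $x\in T_\theta$, a contradiction. ∎

### 5.3. Classification

An *orientation* is a function $\epsilon:\mathcal B\to\{\pm\}$. It selects half-spaces
$$h_B^\epsilon=\{\theta\in M:\epsilon(B)\ell_B(\theta)>0\}.$$
Call $\epsilon$ *admissible* if $h_B^\epsilon\cap h_{B'}^\epsilon\neq\emptyset$ whenever $B,B'$ lie in a common $\mathcal B_v$. This combinatorial device is modelled on Sageev's construction of cube complexes [Sa].

**Theorem 5.4.** *There is a bijection $X\mapsto\epsilon_X$ from symplectic resolutions of $Y=Y^{(4)}$ to admissible orientations. Any two resolutions $X,X'$ are connected by elementary Mukai flops, and the least number needed is*
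$$\#\{B\in\mathcal B:\epsilon_X(B)\neq\epsilon_{X'}(B)\}.$$
*The resolution $X$ is projective if and only if $\bigcap_{B\in\mathcal B}h_B^{\epsilon_X}\ne\emptyset$.*

*Proof.* **Step 1: definition and injectivity.** By Lemma 2.1, $M_x$ is defined for all $x\in X$. Fix $B$ and $\theta\in H_B$. Let $G\subset X$ be the set of centres of the valuations $v$ with $B\in\mathcal B_v$. It is the total transform of $B$ under $T_\theta\dashrightarrow X$. So it is closed, and it is connected by Zariski's connectedness theorem.

For $x\in G$, the set $M_x$ lies on one side of $H_B$, by Lemma 5.3. If $x$ specializes to $x'$, then $M_{x'}\subset M_x$. The side is therefore constant on each irreducible component of $G$, and so on all of $G$. Define $\epsilon_X(B)$ to be this side.

Write $h_B$ for $h_B^{\epsilon_X}$. If $x$ is the centre of $v$ on $X$, then
$$M_x=\bigcap_{B\in\mathcal B_v}h_B.\tag{3}$$
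Thus $\epsilon_X$ is admissible. By (3) it determines the centre of every valuation on $X$, so it determines $X$.

**Step 2: finding a flop.** Let $\epsilon\neq\epsilon_X$ be admissible, and let $\Delta\subset\mathcal B$ be the set where the two differ. Choose $B\in\Delta$ with $h_B$ minimal under inclusion. Say $\epsilon_X(B)=+$. We claim that $P_B^+\subset X$.

Let $v$ be a valuation with $B\in\mathcal B_v$. We first show that $H_B\subset h_{B'}$ for every other $B'\in\mathcal B_v$. Suppose not. Since the two walls are disjoint, $H_B$ then misses the convex set $h_{B'}\cup H_{B'}$. That set meets $h_B$ by (3), so it lies in $h_B$. Hence $h_{B'}\subsetneq h_B$. By minimality $B'\notin\Delta$. But then $h_{B'}^\epsilon=h_{B'}$ is disjoint from $h_B^\epsilon$, which contradicts the admissibility of $\epsilon$.

Therefore the room (3) contains all points of $h_B$ sufficiently near a given point of $H_B$. By (W), the centre of $v$ on $X$ is its centre on $P_B^+$. Every point of $P_B^+$ arises from such a $v$. So $P_B^+$ equals the closed subset $G\subset X$ of Step 1, which proves the claim.

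**Step 3: performing the flop.** The open set $V^+\cap X$ contains $P_B^+$. After shrinking $V$ around $B$ we have $V^+\subset X$. Glue $X\setminus P_B^+$ and $V^-$ along $V\setminus B$ to obtain a smooth scheme $X''$.

A valuation has a centre on $P_B^-$ exactly when it has one on $P_B^+$. So every valuation has exactly one centre on $X''$. By the valuative criterion, $X''$ is separated and proper over $Y$. It is a symplectic resolution, obtained from $X$ by an elementary Mukai flop.

If $B\notin\mathcal B_v$, the flop does not change the centre of $v$. If $B\in\mathcal B_v$, it replaces the room (3) by the adjacent room across $H_B$. So $\epsilon_{X''}$ differs from $\epsilon_X$ exactly at $B$. By induction, $\#\Delta$ elementary flops lead from $X$ to a resolution with orientation $\epsilon$. This proves surjectivity and the upper bound on the number of flops.

**Step 4: the lower bound.** Suppose $X'$ is any elementary Mukai flop of $X$, with centre $P=X\setminus X'$. Apply Step 2 with $\epsilon=\epsilon_{X'}$. The resulting $P_B^+\subset X$ is disjoint from $X'$, because $\epsilon_{X'}(B)=-$. Hence $P_B^+=P$. The $\mathbb P^2$-bundle structure on $P$ is unique, since its fibres are the leaves of the kernel of $\omega|_P$. So $X'=X''$. Thus every elementary flop changes exactly one sign.

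**Step 5: projectivity.** An ample class on a projective $X$ lies in every $M_x$, hence in every $h_B$. Conversely, if $\bigcap_Bh_B$ is nonempty, take a general $\theta$ in it. Then $T_\theta$ is a projective resolution with the same orientation as $X$, so it equals $X$. ∎

Theorem 5.4 proves A(1). It also embeds the flop graph isometrically in the cube $\{\pm\}^{\mathcal B}$. The coordinatewise majority of three admissible orientations is admissible, since on any pair $B,B'$ it agrees with one of the three. This majority is the unique vertex lying on a shortest path between each two of them. This proves A(3). ∎

## 6. Proof of Proposition D

Let $(\mathbb C^*)^2$ act on $(a,b,c)\in\mathbb C^2\oplus\mathbb C^2\oplus\mathbb C$ with weights $(1,0),(0,1),(1,1)$. On the cotangent space, with dual coordinates $a^*,b^*,c^*$, the moment map is
$$\mu=(a\cdot a^*+cc^*,\ b\cdot b^*+cc^*).$$
Let $Z_0$ be the affine quotient of $\mu^{-1}(0)$. Let $Z_\pm$ be the GIT quotients for the characters $\pm\chi$, where $\chi=(1,-1)$. Any two distinct weights above form a basis of $\mathbb Z^2$. So $Z_\pm\to Z_0$ are projective symplectic resolutions of a hypertoric sixfold, and $N^1(Z_\pm/Z_0)$ is spanned by characters [HS].

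A point is $\chi$-stable exactly when both members of one of the pairs $(a,b^*)$, $(a,c^*)$, $(b^*,c)$ are nonzero. For $-\chi$, exchange starred and unstarred letters. Points stable for both characters have closed free orbits, so $Z_+\to Z_0$ is an isomorphism there. The remaining points of $Z_+$ form $E_1\cup E_2$, where
$$E_1=\{a^*=0,\ c^*=0\},\qquad E_2=\{b=0,\ c=0\}.$$
Each $E_j$ is a $\mathbb P^2$-bundle over $T^*\mathbb P^1$, of codimension 2. So $E_1\cup E_2$ is the exceptional locus. The planes of $E_1$ have coordinates $[a:c]$. Those that meet $E_2$ are the ones with $b=0$, and they sweep out a subvariety $F\subset Z_+$ of codimension 3.

The symplectic automorphism
$$\sigma(a,a^*,b,b^*,c,c^*)=(b^*,-b,a^*,-a,c^*,-c)$$
has order 4 and normalizes the torus. It acts on characters by $(p,q)\mapsto(-q,-p)$, with fixed line $\mathbb R\chi$. Let $\sigma$ also act freely on $T^*\mathbb C^*$, through multiplication by $\sqrt{-1}$ on $\mathbb C^*$. Put
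$$Y=(Z_0\times T^*\mathbb C^*)/\langle\sigma\rangle,\qquad X^\pm=(Z_\pm\times T^*\mathbb C^*)/\langle\sigma\rangle.$$
Then $N^1(X^+/Y)$ is one-dimensional, so $X^+$ and $X^-$ are the only terminalizations.

They have no common point over $\operatorname{Sing}Y$. Indeed, an ample divisor on $X^-$ missing such a point would have negative degree on a contracted curve of $X^+$ through that point, which is impossible. For any symplectic resolution $X$, the preimage of the connected set $\operatorname{Sing}Y$ is connected. By Lemma 2.1 it is covered by its two disjoint open intersections with $X^+$ and $X^-$. Hence $X=X^+$ or $X=X^-$.

Suppose $X^+\dashrightarrow X^-$ becomes a Mukai flop after removing closed subsets of codimension at least 4. Pull back to $Z_+\times T^*\mathbb C^*$. The centre $P$ is then an open subset of $(E_1\cup E_2)\times T^*\mathbb C^*$ that contains a general point of $F\times T^*\mathbb C^*$. The fibre of the $\mathbb P^2$-bundle $P$ through that point is a compact leaf of the kernel of $\omega|_P$, so it is the whole plane of $E_1$ through the point. This plane meets $E_2$. Thus $P$ is singular, a contradiction. ∎
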